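\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\mathsf{D}}

\begin{document}

\title{\bf No damping of the form $u^2e^{-(\ln u)^\theta}$ prevents blow-up in the 2D fully parabolic chemotaxis model with/without haptotaxis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Neumann problem for the minimal chemotaxis--haptotaxis model in a disk, with a parabolic equation for the signal. Logistic damping $-u^2$, and even $-u^2/\ln^\gamma u$ with $\gamma<1$, is known to keep all solutions bounded. We prove that for \emph{every} $\theta>0$ the damping $-u^2e^{-(\ln u)^\theta}$ admits finite-time blow-up. This holds for all values of the coefficients, and includes the chemotaxis-only system. For $\theta<1/2$ the classical single-peak collapse cannot survive such damping. Our solutions consist instead of $N$ peaks that collide at one point, and they withstand the damping whenever $\theta>1/(2N+1)$.
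\end{abstract}

\section{Introduction}

Cells that drift up the gradient of a chemical which they secrete themselves tend to aggregate. With birth and death included, the model of Keller and Segel \cite{KS} for this process is
\begin{equation}\label{KS}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+f(u),\qquad \tau v_t=\Delta v-v+u .
\end{equation}
Here $u$ is the cell density, $v$ is the signal, $\chi>0$ and $\tau\ge0$, and Neumann conditions are imposed on the boundary of $\Omega\subset\R^2$. For $f\equiv0$ and $\tau>0$, Herrero and Vel\'azquez \cite{HV} (see also \cite{Sch}) found solutions in which one peak of mass $8\pi/\chi$ collapses at a finite time $T$, with
\begin{equation}\label{HV}
\ln\big((T-t)\|u(\cdot,t)\|_{L^\infty}\big)\sim\sqrt{2|\ln(T-t)|}.
\end{equation}

A logistic source $f(u)=ru-\mu u^2$ with any $\mu>0$ excludes planar blow-up \cite{OTYM}. Xiang \cite{X} showed that it is enough to have $-f(s)\ln s/s^2\to\infty$. In the opposite direction, blow-up in spite of superlinear damping was obtained for parabolic--elliptic systems in dimensions $n\geq3$ by Winkler \cite{W} and Fuest \cite{F}. The recent preprint \cite{Pre} treats blow-up for the fully parabolic system with logistic-type sources, including $n=2$, by means of energy--dissipation inequalities.

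The same competition arises in the cancer invasion model of Chaplain and Lolas \cite{CL}, in which the cells also move up the gradient of an immobile tissue $w$:
\begin{equation}\label{CH}
\left\{\begin{array}{ll}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)-\xi\nabla\cdot(u\nabla w)+f(u,w), & x\in\Omega,\ t>0,\\
\tau v_t=\Delta v-v+u,\qquad w_t=-vw, & x\in\Omega,\ t>0,\\
\partial_\nu u-\chi u\partial_\nu v-\xi u\partial_\nu w=\partial_\nu v=0, & x\in\partial\Omega,\ t>0,\\
(u,v,w)(x,0)=(u_0,v_0,w_0)(x), & x\in\Omega.
\end{array}\right.
\end{equation}
As usual we assume, for some $\alpha\in(0,1)$ and $C>0$, that
\begin{equation}\label{w0}
w_0\in C^{2+\alpha}(\bar\Omega),\qquad w_0\ge0,\qquad |\nabla w_0|^2\le Cw_0,\qquad \partial_\nu w_0=0\ \text{ on }\partial\Omega .
\end{equation}
The choice $w_0\equiv0$ gives back \eqref{KS}. Xiang and Zheng \cite{XZ} extended the criterion of \cite{X} to \eqref{CH}, and asked how weak a damping can be and still suppress planar blow-up. For $f\equiv0$, radial blow-up in \eqref{CH} was recently proved by Mao and Xiang \cite{MX} under the condition $w_0(0)=0$.

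The rate \eqref{HV} suggests an answer to this question. Under the damping $-u^2e^{-(\ln u)^\theta}$, a peak of height $e^L/(T-t)$ with $L\ll|\ln(T-t)|$ loses a mass of roughly $\exp(L-|\ln(T-t)|^\theta)$ while $T-t$ is halved. A collapse at the rate \eqref{HV} would therefore use up infinite mass if $\theta<1/2$, and one might expect $\theta=1/2$ to be the threshold. Our main theorem shows that for $\tau>0$ there is no positive threshold at all. We consider sources satisfying
\begin{equation}\label{f}
f\in C^1([0,\infty)^2),\qquad f(0,w)\ge0,\qquad |f(s,w)|\le C_f(1+s)^2e^{-\ln^\theta(1+s)}
\end{equation}
for $s\ge0$ and $0\le w\le\|w_0\|_{L^\infty}$, and we identify $\R^2$ with $\mathbb C$.

\begin{theorem}\label{main}
Let $\chi,\tau>0$, $\xi\ge0$, let $N\ge2$ be an integer, and let $\frac1{2N+1}<\theta<1$. Let $\Omega\ni0$ be a smooth bounded planar domain. Assume \eqref{w0} and \eqref{f}, and assume that $\Omega$ and $w_0$ are invariant under the rotation by $2\pi/N$. Then there are nonnegative $u_0,v_0\in C_c^\infty(\Omega)$, with $\chi\int_\Omega u_0$ as close to $8\pi N$ as we wish, such that the classical solution of \eqref{CH} blows up at a finite time $T$.

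More precisely, there are $\lambda(t)>0$, $a(t)\in\mathbb C$ and $u_T\in L^1(\Omega)$ such that, as $t\to T$, we have $\lambda/|a|\to0$,
\begin{equation}\label{profile}
u(x,t)-\frac1\chi\sum_{j=0}^{N-1}\frac{8\lambda^2}{(\lambda^2+|x-e^{2\pi ij/N}a|^2)^2}\longrightarrow u_T\quad\text{in }L^1(\Omega),
\end{equation}
and, with $\asymp$ denoting equality up to bounded positive factors,
\begin{equation}\label{rates}
|a(t)|^2\asymp\frac{T-t}{|\ln(T-t)|^{\frac1{2N+1}}},\qquad
\ln\big((T-t)\|u(\cdot,t)\|_{L^\infty}\big)\asymp|\ln(T-t)|^{\frac1{2N+1}} .
\end{equation}
\end{theorem}

In a disk $N$ is at our disposal. Since the logistic case is covered by \cite[Theorem 1.1]{XZ}, we obtain a dichotomy.

\begin{corollary}
Let $\Omega$ be a disk, $\chi,\tau,\mu>0$, $\xi\geq0$, $r\in\R$, $\theta\in[0,1)$, and let $w_0$ be radial and satisfy \eqref{w0}. Let
$$
f(u,w)=u\big(r-w-\mu u\,e^{-\ln^\theta(e+u)}\big).
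$$
Then the solution of \eqref{CH} is global for all smooth nonnegative $(u_0,v_0)$ if and only if $\theta=0$.
\end{corollary}

\begin{remark}
(i) Condition \eqref{f} includes every source $ru-\mu u^k$ with $1<k<2$. The tissue $w_0$ need not be small, and need not vanish at the blow-up point.

(ii) Write the damping as $-u^2/\Gamma(u)$. By Theorem \ref{main}, global existence for all data in a disk with $\tau>0$ requires $\Gamma(s)\le\exp((\ln s)^{o(1)})$ along a sequence $s\to\infty$. We do not prove a converse. In particular, the source $-u^2/\ln^2u$ mentioned in \cite{XZ} is not covered by \eqref{f}.

(iii) The proof uses the rotational symmetry, and it depends on $\tau>0$ in an essential way. For $\tau=0$ and $f\equiv0$, colliding peaks were predicted by Seki, Sugiyama and Vel\'azquez \cite{SSV}, and a collision of two peaks was constructed by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN}. There the distance between the peaks is comparable to $\sqrt{T-t}$.
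\end{remark}

Let us explain the mechanism, taking $\chi=1$. Put $d=|a|$, and let $m=e^{-L}$ be the amount by which the mass in the parabolic region exceeds $8\pi N$. We shall justify the system
$$
\dot a\approx-\frac{2(N-1)}{\tau L}\frac a{d^2},\qquad
(\lambda^2)^{\textstyle\cdot}\approx\frac{4(N-1)^2}3\frac{\lambda^2}{d^2}-\frac m{2\pi NL},\qquad
\dot L\asymp\frac1{d^2L^{2N+1}} .
$$
The first law says that a moving peak has to drag its own signal along. This slows it down by the factor $\tau L$, so the whole cluster is smaller than $\sqrt{T-t}$ by the factor $\sqrt L$. The second law has an unstable equilibrium, which we follow by a shooting argument. The third law is the decisive one. Outside the cluster the density decays like $|x|^{-4N}$, so very little of the excess mass leaks out. Hence $L^{2N+1}\asymp|\ln d|$, and the peaks stay too low for the damping to act.

Several tools are borrowed. The logarithmic drag is analogous to that of Ginzburg--Landau vortices \cite{Neu}. Modulation around the stationary bubble, and the use of second moments to find its scale, are familiar from \cite{RS,Sch,DDDMW}. Deriving weighted estimates from Liouville theorems is common in parabolic gluing \cite{DDW}, and Lemma \ref{liouville} is an analogue of a theorem on ancient caloric functions \cite{LZ}.

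\section{Preliminaries on \eqref{CH} and on the stationary bubble}

Replacing $(u,v)$ by $(\chi u,\chi v)$ preserves \eqref{f}, up to the value of $C_f$. We may therefore take $\chi=1$ in the first equation; the third equation becomes $w_t=-vw/\chi$. The following facts come from the standard contraction argument and Schauder theory; cf.\ \cite{TW} and \cite[Lemma 2.2]{XZ}.

\begin{lemma}\label{local}
For nonnegative $u_0,v_0\in C_c^\infty(\Omega)$, problem \eqref{CH} has a unique nonnegative solution in $C^{2,1}(\bar\Omega\times[0,T_m))$, where $T_m$ is maximal. If $T_m<\infty$, then $\|u\|_{L^\infty}+\|v\|_{W^{1,\infty}}$ is unbounded. On compact subintervals of $[0,T_m)$ the solution persists under small $C^3$ perturbations of $(u_0,v_0)$, and $(u,v)$ varies continuously in $C(\bar\Omega)\times C^1(\bar\Omega)$.
\end{lemma}

By uniqueness, rotational invariance of the data is preserved. We use freely the H\"older, Harnack, $L^p$ and Schauder estimates for linear parabolic equations \cite{Lie}, and the bound (cf.\ \cite{Mora})
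\begin{equation}\label{kernel}
|\nabla_x\mathcal G(x,y,t)|\le C(|x-y|+\sqrt t)^{-3},\qquad0<t\le1,
\end{equation}
for the Neumann heat kernel of $\Omega$. We also need Young's inequality for Stieltjes integrals \cite{Young}. If $\mathcal X$ is a Banach space, and $g$, $k$ are $C^1$ curves in $\mathcal X$, $\mathcal X^*$ with $\frac34$-H\"older seminorms $|g|_{3/4}$, $|k|_{3/4}$, then
\begin{equation}\label{young}
\Big|\int_{t_1}^{t_2}\langle\dot k,g\rangle\,dt-\langle k(t_2)-k(t_1),g(t_1)\rangle\Big|\le C|g|_{3/4}|k|_{3/4}(t_2-t_1)^{3/2}
\end{equation}
with an absolute constant $C$. This follows by comparing successive dyadic Riemann sums.

Fix a smooth, radial, nonincreasing $\psi\geq0$ which equals $1$ on $B_1$ and is supported in $B_2$, and put $\psi_R=\psi(\cdot/R)$. Fix a radial $0\le Z\in C_c^\infty(B_1)$ with $\int Z=1$, and put $Z_\lambda=\lambda^{-2}Z(\cdot/\lambda)$. For $\lambda>0$ let
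$$
\sigma=\sqrt{\lambda^2+|x|^2},\qquad U=\frac{8\lambda^2}{\sigma^4},\qquad V=-4\ln\sigma,\qquad W=\frac{\lambda^2}{\sigma^2}.
$$
Then $\int_{\R^2} U=8\pi$, and
\begin{equation}\label{ident}
\nabla U=U\nabla V,\qquad \Delta V+U=0,\qquad \nabla\cdot(U\nabla|x|^2)=-8\Delta W=U(8W-4).
\end{equation}
The derivatives of $\ln U$ and $V$ with respect to $\ln\lambda^2$ are $1-2W$ and $-2W$. The next lemma describes the deformation of a moving bubble.

\begin{lemma}\label{lemK}
There is a smooth field $K=\tau x\,k(|x|^2/\lambda^2)$, with $k$ independent of $\lambda$, such that
$$
\Delta K+UK=-\tau\nabla V,\qquad\int Z_\lambda U K_ix_j=0\quad(i,j=1,2),
$$
and, for all $i,n\geq0$,
$$
\big|\nabla^i(\lambda\partial_\lambda)^n\big(K-\tau x\ln(\sigma^2/\lambda^2)\big)\big|\le C_{in}\,\sigma^{1-i}.
$$
\end{lemma}

\begin{proof}
Take $\lambda=1$ and $s=|x|^2$. The equation reads $sk''+2k'+2(1+s)^{-2}k=(1+s)^{-1}$. It is solved by $k=k_1/(1+s)$, where
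$$
k_1'(s)=\frac{(1+s)^2}{s^2}\Big(\ln(1+s)-\frac s{1+s}\Big).
$$
This function is smooth at $0$. At infinity $k=\ln(1+s)-2+O(s^{-1}\ln^2s)$, and the expansion can be differentiated. The constant of integration in $k_1$ is chosen so that $\int ZUK\cdot x=0$.
\end{proof}

\begin{lemma}\label{liouville}
Let $\lambda=1$.

{\rm(i)} Every solution $(\phi,h)$ of
\begin{equation}\label{lin}
U\phi_t=\nabla\cdot(U\nabla(\phi-h)),\qquad\tau h_t=\Delta h+U\phi\qquad\text{in }\R^2\times(-\infty,0)
\end{equation}
with $|\phi|+|h|\le C(1+|x|+|t|)^n$ for some $n$ is a polynomial in $t$.

{\rm(ii)} If $\Delta\phi+U\phi=0$ in $\R^2$ and $|\phi|\le C\sigma^{3/2}$, then $\phi\in{\rm span}\{1-2W,\partial_1V,\partial_2V\}$.
\end{lemma}

\begin{proof}
(i) Rescale a backward parabolic cylinder of radius $\sigma(x)/4$ at $(x,t)$ to unit size. There the coefficients of \eqref{lin} are bounded together with all their derivatives. Interior estimates, applied alternately to $h$ and $\phi$, give
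$$
|\nabla^i\partial_t^k(\phi,h)|\le C_{ik}\,\sigma^{2n-i-2k}(1+|t|)^n .
$$
Let $(\phi_k,h_k)=\partial_t^k(\phi,h)$ with $k$ large. The decay justifies the integrations by parts below, and the first equation gives $\int U\phi_k=0$. Put
$$
E_k=\int\big(U\phi_k^2-2U\phi_kh_k+|\nabla h_k|^2\big),\qquad D_k=\int U|\nabla(\phi_k-h_k)|^2+\tau\int h_{k+1}^2 .
$$
By stereographic projection, the Poincar\'e inequality on the unit sphere reads $\int U(g-\bar g)^2\le\int|\nabla g|^2$, where $\bar g=\frac1{8\pi}\int Ug$. Hence $E_k\ge\int U(\phi_k-h_k+\bar h_k)^2\ge0$.

From \eqref{lin} we get $E_k'=-2D_k$ and $D_k'=-2E_{k+1}$. Thus $(-1)^jE_k^{(j)}\ge0$ for all $j$, and Taylor's formula gives $E_k(t)\ge|E_k^{(j)}(t_0)|(t_0-t)^j/j!$ for $t<t_0<0$. As $E_k$ grows at most polynomially, $E_k^{(j)}\equiv0$ for large $j$. So $D_i\equiv0$ for large $i$. This gives $h_{i+1}=0$, and the first equation gives $\phi_{i+1}=0$.

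(ii) In the $k$-th Fourier mode the regular solution is $r^k(k+1+(k-1)r^2)/(1+r^2)$. For $k\ge2$ it grows like $r^k$.
\end{proof}

\section{Bootstrap estimates and the proof of Theorem \ref{main}}

\subsection{Initial data and bootstrap assumptions}

Put
$$
l(r)=\ln(e+1/r),\qquad\Lambda(r)=l(r)^{\frac1{2N+1}},\qquad\kappa=\tfrac43(N-1)^2 .
$$
For $a\ne0$ let $d=|a|$, $a_j=e^{2\pi ij/N}a$, $U_j=U(\cdot-a_j)$, $V_j=V(\cdot-a_j)$, $\sigma_*=\min_j\sigma(\cdot-a_j)$, and
$$
\rho=|x|+d,\quad Y=\frac{|x^N-a^N|^{1/N}}d,\quad\bar V=-4\ln|x^N-a^N|,\quad H(x)=-4\sum_{j\ne0}\ln\frac{|x+a-a_j|}{|a-a_j|}.
$$
Note that $\nabla\bar V=-4N\nabla\ln Y$ and $\nabla H(0)=-2(N-1)a/d^2$. Fix $\sigma_0=\sigma_0(N)\le\frac1{10N}$ so small that $Y<2$ on $B_{2\sigma_0d}(a)$ and $|x||\nabla H(x)|\le\frac12$ for $|x|\le\sigma_0d$. Fix $r_1<\frac1{10}$ with $\bar B_{4r_1}\subset\Omega$.

\medskip\noindent\textbf{Parameters.} For $|x|\le\sigma_0d$ we write
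\begin{equation}\label{dec}
\begin{aligned}
u(a+x,t)&=U(1+\phi), &\phi&=\beta\cdot K+\vp,\\
v(a+x,t)&=V+h, &h&=\gamma+\beta\cdot(K+x)+\eta .
\end{aligned}
\end{equation}
The functions $\lambda(t)$ and $a(t)$ are determined by $\int Z_\lambda U\phi=0$ and $\int Z_\lambda U\phi\,x=0$. We then set $\gamma=\int Z_\lambda h$ and $\beta=\int Z_\lambda\nabla(h-\phi)$. By Lemma \ref{lemK},
\begin{equation}\label{orth}
\int Z_\lambda U\vp=0,\quad\int Z_\lambda U\vp\,x=0,\quad\int Z_\lambda\eta=0,\quad\int Z_\lambda\nabla(\eta-\vp)=0 .
\end{equation}
The function $L(t)$ is defined by
\begin{equation}\label{defL}
\int_\Omega u\Psi=8\pi N+e^{-L},\qquad\Psi=\frac1{1+\Xi},\qquad\Xi=\frac{(Y-2)_+^{4N}}{(ML)^{2N}},
\end{equation}
where $M=M(N,\tau)$ will be fixed in Lemma \ref{mass}. The left side of the first identity is nondecreasing in $L$, and the right side has negative derivative. So $L$ is unique, and the implicit function theorem applies to it. Finally put
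$$
m=e^{-L},\qquad\eps=\frac\lambda d,\qquad q=\frac m{Ld^2},\qquad X=2\pi N\kappa\,\frac{L\eps^2}m .
$$

\noindent\textbf{Initial data.} Let $d_0$ be small, $a=d_0$ and $L_0=\Lambda(d_0)$. Define $\lambda$ by $2\pi N\kappa L_0\eps^2=e^{-L_0}$, and put
$$
F_0=\int Z_\lambda(x)\sum_{j\ne0}\nabla V_j(a+x)\,dx,\qquad\beta=\frac{F_0}{\tau\ln\eps^{-2}} .
$$
Fix a radial $0\le\tilde Z\in C_c^\infty(B_2\setminus\bar B_1)$ with integral one, and scale it like $Z$. For a function $g$ write $\Sigma g(x)=\sum_jg(e^{-2\pi ij/N}x-a)$. For $\varsigma\in[\frac34,\frac32]$ we take
\begin{equation}\label{data}
\begin{aligned}
u_0&=\Sigma\big(\psi_{\sigma_0d_0}U(1+\beta\cdot K)+m_0\tilde Z_\lambda\big),\\
v_0&=\psi_{2r_1}\sum_jV_j+\Sigma\big(\psi_{\sigma_0d_0}\,(\beta\cdot(K+x)-F_0\cdot x)\big),
\end{aligned}
\end{equation}
with $m_0\asymp e^{-L_0}$ chosen so that $\int_\Omega u_0=8\pi N+\varsigma e^{-L_0}$. For small $d_0$ these data are nonnegative, and their parameters are exactly the chosen $\lambda,a,\beta$. At $t=0$ we have $m=\varsigma e^{-L_0}$, $X=1/\varsigma+o(1)$, and
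\begin{equation}\label{init}
\vp=m_0\tilde Z_\lambda/U,\qquad|\nabla\eta|\le C\sigma/d_0^2,\qquad|\Delta\eta|\le C\eps^2/d_0^2,
\end{equation}
with $C=C(N)$.

\medskip\noindent\textbf{Bootstrap assumptions.} Let $A,B>1$. We call the solution \emph{trapped} on $[0,t]$ if the parameters continue as $C^1$ functions on $[0,t]$ and satisfy there:
\begin{itemize}
\item[(B1)] $|\vp|+\sigma|\nabla\eta|\le A(\sigma/d)^{3/2}$ for $|x|\le\sigma_0d$;
\item[(B2)] $0<d\le2d_0$ and $|\tau Ld^2\beta+2(N-1)a|\le d$;
\item[(B3)] $B^{-1}\le L/\Lambda(d)\le B$;
\item[(B4)] $u\le Aq(Y^{-4N}+L^{-2N})$ in $\Omega$, and $u\le(|x|\,l(|x|))^{-2}$ for $|x|\ge2d$;
\item[(B5)] $\|\nabla w\|_{L^\infty}\le\|\nabla w_0\|_{L^\infty}+1$;
\item[(B6)] $|X-1|\le\frac12$.
\end{itemize}
We shall choose first $A$, then $B$, then $d_0$, so that (B1)--(B5) hold strictly as long as the solution is trapped. All lemmas below concern trapped solutions with $d_0$ small.

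The letter $C_0$ denotes constants that depend only on $N$, $\tau$ and the fixed cut-off functions. The constants in $\lesssim$, $\asymp$, $O(\cdot)$, $C$, $C_\delta$, $c_\delta$ may also depend on $A,B,\Omega,\chi,\xi,f,w_0$, but never on $d_0$, $\varsigma$ or $t$. The symbol $o(1)$ refers to $d_0\to0$ with $A,B$ fixed, uniformly in $\varsigma$ and $t$.

By (B6), $\eps^2\asymp m/L$ and $q\asymp\lambda^2/d^4$ with constants $C_0$, and $\ln\eps^{-2}=L+O(\ln L)$. By (B3), $m$ and $\eps$ are smaller than any fixed power of $1/l(d)$ and larger than any fixed positive power of $d$. In particular $\lambda\ge d^{5/4}$. Next, (B1), (B2) and Lemma \ref{lemK} give $|\phi|\lesssim\sigma/d$ and $|\nabla h|\lesssim1/d$. Together with (B4) this yields
\begin{equation}\label{rough}
\Big|u-\sum_jU_j\Big|\lesssim\frac1{\sigma_*^2\,l(\sigma_*)^2},\qquad u\lesssim\sigma_*^{-2}\le\lambda^{-2},\qquad\int_\Omega u\lesssim1 .
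\end{equation}
The function $(1+s)e^{-\ln^\theta(1+s)}$ is eventually increasing, so $|f|\lesssim(1+u)\lambda^{-2}e^{-|\ln d|^\theta}$. Since $\theta>\frac1{2N+1}$, (B3) implies
\begin{equation}\label{fsmall}
|f(u,w)|\le m^{10}d^{-2}(1+u).
\end{equation}
This is the only place where the lower bound on $\theta$ is used.

\medskip\noindent\textbf{Local variables.} Given a trapped time $t_0$, put $d_*=d(t_0)$. The \emph{local variables at $t_0$} are obtained as follows. We replace $(x,t)$ by $((x-a(t))/d_*,(t-t_0)/d_*^2)$, and $u,\lambda,a,\beta$ by $d_*^2u,\lambda/d_*,a/d_*,d_*\beta$, and we add a constant to $v$ so that \eqref{dec} persists. The names are kept. With $p=\dot a-\beta$, Lemma \ref{lemK} and \eqref{ident} turn \eqref{CH} into
\begin{align}
u_t&=\nabla\cdot\big(U[\nabla(\vp-\eta)+p+G]\big)+Ug_1,\label{E1}\\
\tau v_t&=\Delta\eta+U\vp+\tau p\cdot\nabla V+g_2\label{E2}
\end{align}
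for $|x|\le\sigma_0$, where
\begin{equation}\label{defG}
G=-\phi(\nabla h-\dot a)-\xi(1+\phi)\nabla w,\qquad Ug_1=d_*^4f,\qquad g_2=\tau\dot a\cdot\nabla h-d_*^2v .
\end{equation}
In the last two formulas $f$ and $v$ have their original values. At $t=0$, (B5) and \eqref{fsmall} give $|\nabla w|+|g_1|\lesssim m^{10}$.

\begin{lemma}\label{modul}
In the original variables, $|\dot\lambda|+|\dot a-\beta|\lesssim\eps^{1/2}/d$. Consequently,
\begin{equation}\label{speed}
\frac1{C_0dL}\le-\dot d\le|\dot a|\le\frac{C_0}{dL},\qquad-\big(d^2\Lambda(d)\big)^{\textstyle\cdot}\asymp1 .
\end{equation}
\end{lemma}

\begin{proof}
Use local variables, and let $Z^0=Z$ and $Z^i=y_iZ$. The three integrals $\int uZ^i(x/\lambda)$ are constant in time. Differentiating them and using \eqref{E1} and (B1), we find
$$
\dot\lambda\int U\,y\cdot\nabla Z^i\,dy+p\cdot\int U\nabla Z^i\,dy=O(\eps^{1/2})+O(\eps)(|\dot\lambda|+|p|),
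$$
where $U$ is taken with $\lambda=1$ in the integrals. The matrix on the left is diagonal. Its entries are $-2\int U(2W-1)Z<0$ and $-\int Zy_i\partial_iU>0$. This proves the first claim, and \eqref{speed} follows from (B2) and (B3).
\end{proof}

Up to scaling, the matrix just inverted is the Jacobian of the conditions defining $(\lambda,a)$. Hence at every trapped time the parameters can be continued, and they depend continuously on the solution. By \eqref{speed}, $d\le d_0$ and $t\lesssim d_0^2\Lambda(d_0)$.

\subsection{Estimates away from the peaks}

For $0<\delta\le\sigma_0$ let $\Omega_\delta(t)=\{x\in\Omega:\min_j|x-a_j|\ge\delta d\}$.

\begin{lemma}\label{signal}
We have $|\nabla v|\lesssim1/\sigma_*$ and $v\lesssim l(\sigma_*)$ in $\Omega$, and {\rm(B5)} holds strictly. Moreover,
\begin{align}
\rho|\nabla(v-\bar V)|+\rho|\nabla w|&\le C_\delta\Lambda(\rho)^{-3/4}\quad\text{in }\Omega_\delta,\label{grad}\\
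\rho^2(|\Delta v|+|\Delta w|+u)&\le C_\delta\Lambda(\rho)^{-3/4}\quad\text{in }\Omega_\delta\cap B_{r_1}.\label{lap}
\end{align}
\end{lemma}

\begin{proof}
Put $z=v-\psi_{2r_1}\sum V_j$. For $t<0$ put $z=\psi(2t/d_0^2)z(\cdot,0)$ and freeze the parameters. Then $\tau z_t=\Delta z-z+S$ with Neumann conditions, $z=0$ for $t\le-d_0^2$, and
\begin{equation}\label{S}
|S|\lesssim\frac1{L\sigma_*(\sigma_*+d)}+\frac1{\sigma_*^2\,l(\sigma_*)^2}.
\end{equation}
For $t>0$ this follows from \eqref{rough}, Lemma \ref{modul} and $\partial_tV_j=-\dot a_j\cdot\nabla V_j-4\lambda\dot\lambda/\sigma(\cdot-a_j)^2$; when $|x|\ge2d$ we also use $\sum\dot a_j=0$. For $t<0$ it follows from \eqref{data} and Lemma \ref{lemK}, because $\beta\cdot(K+x)-F_0\cdot x=\tau\beta\cdot x\,(\ln(\sigma^2/d^2)+O(1))$, with the corresponding bounds on derivatives.

Let $x\in\Omega_\delta(t)$ and $Q_r=(B_r(x)\cap\Omega)\times(t-r^2,t)$. By \eqref{speed}, for $-d_0^2\le t'<t$,
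$$
|a(t')-a(t)|\lesssim\sqrt{t-t'},\qquad d(t')^2L(t')\gtrsim t-t' .
$$
So for a small $c_\delta$ the cylinder $Q_{c_\delta\rho}$ stays at distance at least $c_\delta\rho$ from the centres, and $|S|\le C_\delta\rho^{-2}/\Lambda(\rho)$ in it. Now let $r\ge c_\delta\rho$ and $t'>t-r^2$. Then $d(t')\le C_\delta r$, so $L(t')\ge c_\delta\Lambda(r)$, and
$$
\int_{B_r(x)\cap\Omega}|S(\cdot,t')|\lesssim\frac{\ln(e+r/d(t'))}{L(t')}+\frac1{l(r)}
\lesssim\frac{\ln L(t')+\ln\big(e+\frac{r^2}{t-t'}\big)}{L(t')}+\frac1{l(r)} .
$$
Hence $\iint_{Q_r}|S|\le C_\delta r^2\Lambda(r)^{-3/4}$. We use Duhamel's formula and \eqref{kernel}, and sum over dyadic $r$. This gives $|\nabla z|\le C_\delta\rho^{-1}\Lambda(\rho)^{-3/4}$, and \eqref{grad} follows. Combining it with (B1) we get $|\nabla v|\lesssim1/\sigma_*$. Since $\int_\Omega v\lesssim1$, we also get $v\lesssim l(\sigma_*)$.

Let in addition $|x|\le r_1$, and work in $Q_{c_\delta\rho}\cap\{t'\ge0\}$. By \eqref{rough} and interior H\"older estimates, the scale-invariant H\"older norm of $u-v$ on a smaller cylinder is at most $C_\delta(\rho\,l(\rho))^{-2}$. The function $\tilde v(\cdot,t')=v(\cdot,t')-\bar V(\cdot,t)$ solves $\tau\tilde v_{t'}=\Delta\tilde v+u-v$. It satisfies $\rho|\nabla\tilde v|\le C_\delta\Lambda(\rho)^{-3/4}$, by \eqref{grad} and $|\partial_t\nabla\bar V|\le C_\delta\rho^{-3}/L$. Schauder estimates now give the bound on $\Delta v$. If the cylinder meets $t'=0$ we use the estimates up to the initial time; the data \eqref{data} satisfy the required bounds with all scaled derivatives.

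Finally, $w=w_0e^{-I/\chi}$ with $I=\int_0^tv$. We change variables from $t'$ to $r=d(t')$ and use $\sigma_*\ge r^{5/4}$ to get
$$
I+|\nabla I|\lesssim\int_0^{d_0}r^{-1/4}\Lambda(r)\,dr=o(1).
$$
This improves (B5). In the same way $\int_0^tu\lesssim\int_d^{d_0}\sigma_*^{-2}r\Lambda(r)\,dr\lesssim1/\rho$; here we use $\sigma_*\ge|x|/2$ when $r\le|x|/2$, and $\sigma_*\ge r^{5/4}$ otherwise. As $\Delta I=\tau(v-v_0)+I-\int_0^tu$ and $v+v_0\le C_\delta l(\rho)$, we obtain $|\Delta w|\le C_\delta/\rho$.
\end{proof}

The next lemma shows how slowly the excess mass leaks out.

\begin{lemma}\label{mass}
There is a constant $C_A$, independent of $B$, such that
$$
d^2L^{2N+1}|\dot L|\le C_A\quad\text{for }t\ge0,\qquad d^2L^{2N+1}\dot L\ge1/C_A\quad\text{for }t\ge d_0^2 .
$$
If $B$ is large in terms of $A$, then {\rm(B3)} holds strictly.
\end{lemma}

\begin{proof}
Differentiating \eqref{defL} gives
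\begin{equation}\label{Ldot}
\dot L\Big(m+\int_\Omega u\,\partial_L\Psi\Big)=\int_\Omega uJ+\int_{\partial\Omega}u\,\partial_\nu\Psi-\int_\Omega f\Psi ,
\end{equation}
where $J=-(\partial_t+\Delta+\nabla(v+\xi w)\cdot\nabla)\Psi$, computed with $L$ frozen. By (B4) and \eqref{fsmall}, the bracket equals $m(1+o(1))$ and the last two terms are $O(m^{10}/d^2)$.

We have $J=0$ for $Y\le2$. For $Y>2$ write $\D=Y\partial_Y$. Since $\ln Y$ is harmonic there,
$$
J=\Psi^2\,\D\Xi\,\Big\{\partial_t\ln Y+|\nabla\ln Y|^2\Big(\frac{2(4N-1)}{Y-2}-2\Psi\D\Xi\Big)+\nabla(v+\xi w-\bar V)\cdot\nabla\ln Y\Big\}.
$$
In this region $\rho\asymp dY$ and $|\nabla\ln Y|\asymp1/(dY)$. Moreover, by (B2), Lemma \ref{modul} and $|a^N/(x^N-a^N)|\le\frac14$,
$$
\partial_t\ln Y=-{\rm Re}\Big[\frac{\dot a}a\Big(1+\frac{a^N}{x^N-a^N}\Big)\Big]\asymp\frac1{d^2L}.
$$
The constants in these three relations depend only on $N$ and $\tau$. Since $\Psi\D\Xi\le C(N)Y^2/(ML)$, we can fix $M=M(N,\tau)$ so that the negative term is at most $\frac12\partial_t\ln Y$. By \eqref{grad} the last term is negligible, because $\Lambda(\rho)^{-3/4}=o(Y^{-1}+Y^2/L)$. Indeed, $Y^{-1}+Y^2/L\ge L^{-1/3}$, and $\Lambda(\rho)\asymp L$ for $Y\le L$. Therefore, with constants $C_0$,
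$$
J\asymp\frac{\Psi^2\,\D\Xi}{d^2Y^2}\Big(\frac1{Y-2}+\frac{Y^2}L\Big).
$$
By (B4),
$$
0\le\int_\Omega uJ\le C_0A\,\frac q{L^{2N}}\Big(\int_2^{\sqrt L}\Big(\frac1{Y^2}+\frac YL\Big)dY+\int_{\sqrt L}^\infty\Big(\frac{Y^2}L\Big)^{1-2N}\frac{dY}Y\Big)\le C_0A\,\frac q{L^{2N}} .
$$
As $q=m/(Ld^2)$, this proves the upper bound. In particular $d$, $m$ and $q$ change by factors $1+o(1)$ on time intervals of length $d^2$.

By (B1) and (B2) there is $\delta=\delta(A)\le\sigma_0/2$ such that
\begin{equation}\label{deltaA}
U/2\le u(a+\cdot)\le2U\qquad\text{on }B_{2\delta d}.
\end{equation}
In $\Omega_\delta\cap\{Y\le5\}$, rescaled by $d$, the equation for $u/q(t)$ has a drift bounded independently of $B$ and a source $o(1)$. For $t\ge d_0^2$, Harnack's inequality on $[t-d^2,t]$ and \eqref{deltaA} give $u\ge q/C_A$ on $\{3\le Y\le4\}$. Thus $\int uJ\ge qL^{-2N}/C_A$, which is the lower bound.

By \eqref{speed}, for $t\geq d_0^2$ the derivative of $L^{2N+1}$ with respect to $l(d)$ lies between two positive constants independent of $B$. On $[0,d_0^2]$ we have $L^{2N+1}=(1+o(1))l(d)$. The last claim follows by integration.
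\end{proof}

\begin{lemma}\label{barrier}
We have $u\le C_0q(Y^{-4N}+L^{-2N})$ in $\Omega$, and $u\le\frac12(|x|\,l(|x|))^{-2}$ for $|x|\ge2d$. In particular, {\rm(B4)} holds strictly if $A>C_0$.
\end{lemma}

\begin{proof}
Take $\delta$ from \eqref{deltaA} and work in $\Omega_\delta\cap B_{r_1}$. The linear operator
$$
\mathcal Pg=g_t-\Delta g+\nabla\cdot(g\nabla(v+\xi w))-2C_fug
$$
satisfies $\mathcal Pu\le2C_f$. With $\mathcal L=\Delta-\nabla\bar V\cdot\nabla$, Lemma \ref{signal} gives
$$
|\mathcal Pg-g_t+\mathcal Lg|\le C_\delta\Lambda(\rho)^{-3/4}\big(\rho^{-1}|\nabla g|+\rho^{-2}|g|\big).
$$
For functions of $Y$ we have $\mathcal L(Y^{-4N}g)=Y^{-4N}|\nabla\ln Y|^2(\D^2-4N\D)g$. Put $y=Y/\sqrt L$ and
$$
P=Y^{-4N}\Big(1+\frac Y{1+Y}+y\Big)+\iota\Big(1-\frac{|x|^2}{d^2}\Big)\psi_{d/4}.
$$
The image of the first summand under $\mathcal L$ is at most $-Y^{-4N}|\nabla\ln Y|^2\big(\frac Y{(1+Y)^2}+y\big)$. This vanishes only at $x=0$, and near that point the image of the second summand is negative. So for a small $\iota=\iota(N)>0$,
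$$
-\rho^2\mathcal LP\ge c_\delta P\quad(Y\le2),\qquad-\rho^2\mathcal LP\ge C_0^{-1}(Y^{-1}+y)Y^{-4N}\quad(Y\ge2).
$$
By \eqref{speed} and Lemma \ref{mass}, $|\partial_t(qP)|\le C_0qP/(d^2L)$ for $Y\ge2$, and the same holds with $C_\delta$ for $Y\le2$. Also $\rho|\nabla P|\le C_\delta P$ and $Y^{-1}+y\ge L^{-1/4}$. Hence there is $y_0=y_0(N,\tau)\in(0,1)$ such that
$$
\mathcal P(qP)\ge\frac{c_\delta\,q}{L^{1/4}\rho^2Y^{4N}}\quad(y\le y_0),\qquad
\mathcal P(qP)\ge-\frac{C_0\,q}{d^2L^{2N+1}}\quad(y\ge y_0).
$$
Here we used that $\rho^{-2}\Lambda(\rho)^{-3/4}=o(1/(d^2L))$ for $y\ge y_0$. Furthermore,
$$
\mathcal P(qL^{-2N})\ge qL^{-2N}\Big(\frac1{C_0d^2L}-\frac{C_\delta}{\rho^2\Lambda(\rho)^{3/4}}\Big).
$$
It follows that $\bar u=q(P+M_1L^{-2N})$, with $M_1=M_1(N,\tau)$ large, satisfies $\mathcal P\bar u\ge q/(d^2L^{2N+1})\ge2C_f$.

We have $u\le C_0\bar u$ at $t=0$ by \eqref{data}, where $\min_j|x-a_j|\le\delta d$ by \eqref{deltaA}, and for $|x|\ge r_1$ by (B4). The comparison principle gives the first claim. Note that its constant does not depend on $\delta$.

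For the second claim let $b=\frac12(|x|\,l(|x|))^{-2}$. For $|x|\ge2d$ we have $-x\cdot\nabla\bar V=4N\,{\rm Re}\frac{x^N}{x^N-a^N}\ge2N\ge4$. Hence $\mathcal Pb\ge b/|x|^2\ge2C_f$ for $2d\le|x|\le r_0$, where $r_0\le r_1$ is small and independent of $d_0$. On $|x|=2d$ we have $u\lesssim q=o(b)$. In $\Omega\setminus B_{r_0/2}$ the functions $u,\nabla v,\nabla w$ are $O(1)$, and $u_0=0$. Since $t=o(1)$, H\"older estimates up to the boundary give $u=o(1)$ for $|x|\ge r_0$. Comparison completes the proof.
\end{proof}

\subsection{Estimates near a peak}

In this subsection we use the local variables at a trapped time, with $|x|\le\sigma_0$ and $-1\le t\le0$. Unless stated otherwise, $t$ is not earlier than the initial time. The symbol $\eps$ now stands for the number $\lambda(0)$, and we put
$$
\ell_R=\ln(e+R^2/\eps^2),\qquad[g]=g(t_2)-g(t_1).
$$
By the preceding lemmas, $d=1+o(1)$, $L=L(0)+o(1)$, $\lambda\asymp\eps$, and
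\begin{equation}\label{sizes}
\begin{gathered}
|\vp|+|\eta|+\sigma|\nabla\eta|\lesssim\sigma^{3/2},\qquad|\dot\lambda|+|p|\lesssim\eps^{1/2},\qquad|G|\lesssim\sigma,\\
|\nabla w|+|g_1|\lesssim m^{10},\qquad|\beta|+|g_2|\lesssim1/L .
\end{gathered}
\end{equation}

\begin{lemma}\label{incr}
We have $|\dot\lambda|/\lambda+|\dot\gamma|+\eps|\dot\beta|\lesssim\eps^{-1/2}$. If $\eps\le R\le\sigma_0/2$ and $|t_2-t_1|\le R^2$, then
$$
|[\ln\lambda]|+|[\gamma]|+R\,\ell_R|[\beta]|\lesssim R^{3/2}.
$$
\end{lemma}

\begin{proof}
Differentiate $\gamma=\int Z_\lambda h$ and $\beta=-\int(h-\phi)\nabla Z_\lambda$. Insert $h_t=v_t-V_t$ and $U\phi_t=u_t-(1+\phi)U_t$, and use \eqref{E1}, \eqref{E2} and \eqref{sizes} after integrating by parts. The constant $\gamma$ does not contribute to the terms containing $\partial_tZ_\lambda$, as these have integral zero. This gives the first claim. It also gives the second for $R\le M_2\eps$, with $M_2$ any fixed constant.

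Let $R\ge M_2\eps$ with $M_2$ large, and let $\zeta=\psi_R-\psi_{R/2}$. We test \eqref{E1} with $\zeta$. Odd terms drop out, and we get $[\int U\zeta]=O(\eps^2R^{-1/2})$. Since $\partial U/\partial(\lambda^2)\asymp R^{-4}$ on the support of $\zeta$, this bounds $[\ln\lambda]$. Testing \eqref{E2} with $\zeta$ then bounds $[\gamma]$. Testing \eqref{E2} with $x_i\zeta$ gives
$$
\Big[\beta_i\int(K_i+x_i)x_i\zeta\Big]=O(R^{9/2}).
$$
By Lemma \ref{lemK} the integral is comparable to $R^4\ell_R$, and its increment is $O(R^4|[\ln\lambda]|)$. This bounds $[\beta]$.
\end{proof}

The scale $\lambda$ is governed by the following localized second moment identity.

\begin{lemma}\label{virial}
If $\eps\le R\le\sigma_0/2$ and $0\le t_2-t_1\le R^2$, then
$$
8\pi\ell_R\big([\lambda^2]-\tau\lambda^2(t_1)[\gamma]\big)=\int_{t_1}^{t_2}\Big(\frac{8\pi}3\tau^2|\beta|^2\ell_R^3\lambda^2-\frac{4m}N\Big)dt+O\big(\eps^2R^{3/2}+\eps^2\ell_RR^3\big).
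$$
\end{lemma}

\begin{proof}
Test \eqref{E1} with $|x|^2\psi_R$, test \eqref{E2} with $8W\psi_R$, and subtract. The terms containing $p$ vanish by parity. By \eqref{ident}, the terms $\int\psi_R\eta\Delta W$ cancel, and so do the terms $\int\psi_RUW\vp$. By \eqref{sizes}, the terms containing $g_1$, $g_2$, $\nabla w$ or a derivative of $\psi_R$ are $O(\eps^2R^{-1/2})$. Therefore
\begin{equation}\label{vir}
\frac{\rm d}{{\rm d}t}\int u|x|^2\psi_R-8\tau\int W\psi_Rv_t=-4\int\psi_RU\vp+2\int\psi_RU\phi\,x\cdot(\nabla h-\dot a)+O(\eps^2R^{-1/2}).
\end{equation}

\emph{The right side.} By \eqref{defL}, (B4) and symmetry, $\int_{B_{\sigma_0}}U\vp=m/N+O(\eps^2)$. Hence $\int\psi_RU\vp=m/N+O(\eps^2R^{-1/2})$. Both $\phi$ and $x\cdot(\nabla h-\dot a)$ have the form
$$
\tau\beta\cdot x\ln(\sigma^2/\lambda^2)+O(\sigma/L+\sigma^{3/2}).
$$
So the second term on the right equals
$$
2\tau^2\int\psi_RU(\beta\cdot x)^2\ln^2(\sigma^2/\lambda^2)+O(\eps^2)=\frac{8\pi}3\tau^2|\beta|^2\ell_R^3\lambda^2+O(\eps^2).
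$$

\emph{The first term on the left.} The derivative of $\int U|x|^2\psi_R$ with respect to $\lambda^2$ is $8\pi\ell_R+O(1)$, and $\int U\vp|x|^2\psi_R=O(\eps^2R^{3/2})$. By Lemma \ref{incr},
$$
\Big[\int u|x|^2\psi_R\Big]=8\pi\ell_R[\lambda^2]+O(\eps^2R^{3/2}).
$$

\emph{The second term on the left.} Put $r_k=2^{-k}R$ and take $n\lesssim\ell_R$ with $r_n\asymp\eps$. Write $\psi_R=\sum_{k\le n}\zeta_k$, where $\zeta_k=\psi_{r_k}-\psi_{r_{k+1}}$ for $k<n$ and $\zeta_n=\psi_{r_n}$. Let $\mathcal X_k$ be the space of radial $C^2$ functions supported in the support of $\zeta_k$, with norm $\sum_{i\le2}r_k^{2+i}\|\nabla^ig\|_{L^\infty}$.

By Lemma \ref{incr}, the curve $W\zeta_k\in\mathcal X_k$ has $\frac34$-H\"older seminorm $O(\eps^2)$. The curve $v\in\mathcal X_k^*$ has $\frac34$-H\"older seminorm $O(1)$. For time increments below $r_k^2$ this follows from \eqref{E2}, which gives $\|v_t\|_{\mathcal X_k^*}\lesssim r_k^{-1/2}$. For larger increments it follows from Lemma \ref{incr}, since the radial part of $v$ is $V+\gamma+O(\sigma^{3/2})$. We apply \eqref{young} for each $k$ and sum:
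\begin{align*}
\int_{t_1}^{t_2}\!\!\int W\psi_Rv_t&=\int W(t_1)\psi_R[v]+O(\eps^2\ell_RR^3)\\
&=\pi\lambda^2(t_1)\ell_R[\gamma]+O\big(\eps^2R^{3/2}+\eps^2\ell_RR^3\big).
\end{align*}
In the last step we used $\int W\psi_R=\pi\lambda^2(\ell_R+O(1))$ and $|[V]|\lesssim W|[\ln\lambda]|$. Integrating \eqref{vir} in time completes the proof.
\end{proof}

\begin{lemma}\label{laws}
We have $\tau L\beta=-2(N-1)a+o(1)$, so {\rm(B2)} holds strictly. Moreover, for $-1\le t_1\le t_2\le0$,
\begin{equation}\label{ode}
[X]=\kappa\int_{t_1}^{t_2}(X-1)\,dt+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $R$. On $|x|=R$, Lemma \ref{signal} gives $\nabla h=\nabla H+o(1)$, while \eqref{dec} gives $\nabla h=\tau L\beta+O(R^{1/2})+o(1)$. Letting $d_0\to0$ and then $R\to0$, we obtain $\tau L\beta=\nabla H(0)+o(1)$.

On the same circle $v_t=o(1)$, by \eqref{lap} and $\dot a=o(1)$. Averaging over circles of small radius gives $[\gamma]=o(1)$.

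Now split $[t_1,t_2]$ into $O(R^{-2})$ intervals of length at most $R^2$, and apply Lemma \ref{virial} to each. For fixed $R$ we have $\ell_R=L(1+o(1))$ and $\tau^2|\beta|^2\ell_R^2=3\kappa+o(1)$. Hence
$$
[\lambda^2]=\int_{t_1}^{t_2}\Big(\kappa\lambda^2-\frac m{2\pi NL}\Big)dt+\eps^2\big(O(R)+o(1)\big).
$$
As $R$ is arbitrary, this is \eqref{ode}.
\end{proof}

\begin{lemma}\label{inner}
If $A$ is large in terms of $N$ and $\tau$, then {\rm(B1)} holds with $A/2$ in place of $A$.
\end{lemma}

\begin{proof}
Otherwise there are a sequence of trapped solutions with $d_0\to0$ and, in suitable local variables, points $(x_*,0)$ at which
\begin{equation}\label{bad}
|\vp|+\sigma|\nabla\eta|\ge\tfrac A2\sigma^{3/2}.
\end{equation}
We omit the index of the sequence and pass to subsequences freely.

\medskip
\textbf{Case I: $|x_*|$ stays away from $0$.} Let $H$ be taken at $t=0$. By Lemmas \ref{signal} and \ref{laws}, $\nabla\eta=\nabla H-\nabla H(0)+o(1)$ at $x_*$. So $\sigma|\nabla\eta|\le C_0\sigma^2+o(1)$ there.

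Fix a small $\delta$ and put $g=u|x|^4e^{-H}/(8\eps^2)$ on $\delta\le|x|\le\sigma_0$. By Lemmas \ref{barrier} and \ref{signal}, $0\le g\le C_0$ and
$$
g_t=\Delta g+\Big(\nabla H-\frac{4x}{|x|^2}+o(1)\Big)\cdot\nabla g+o(1).
$$
Since $|x||\nabla H|\le\frac12$, the function $|x|^2-t$ is a supersolution of this equation with margin at least $1$. By \eqref{ode}, $|\lambda^2/\eps^2-1|\le C_0|t|+o(1)$. Hence $|g-1|\le C_0|t|+C\delta+o(1)$ on $|x|=\delta$. If the initial time lies in $[-1,0]$, then \eqref{data} gives $|g-1|\le C_0(|x|^2-t)+o(1)$ at that time. By comparison,
$$
|g-1|\le C_0(|x|^2-t)+C\delta+o(1).
$$
Now $1+\phi=ge^H+o(1)$ and $\beta\cdot K=\nabla H(0)\cdot x+o(1)$. As $\delta$ is arbitrary, $|\vp|\le C_0\sigma^2+o(1)$ at $(x_*,0)$. This contradicts \eqref{bad} for large $A$.

\medskip
\textbf{Compactness in the remaining cases.} Now $x_*\to0$. Either $|x_*|/\eps\to\infty$, and we put $R=|x_*|$ (Case II), or $|x_*|/\eps$ is bounded, and we put $R=\eps$ (Case III).

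Before the initial time we extend $\lambda,\beta,\gamma,\vp,\eta$ as constants in $t$. There \eqref{E1} and \eqref{E2} hold with $p=0$, $g_1=0$, $G=\nabla(\eta-\vp)$ and $g_2=-\Delta\eta-U\vp$. By \eqref{init} and \eqref{sizes}, we have $|G|\lesssim\sigma^{3/4}$ and $|g_1|+|g_2|\lesssim\sigma^{-1/4}$ on all of $[-1,0]$.

Put $x=Ry$ and $t=R^2s$, and let a superscript $0$ denote values at $t=0$. Define
$$
(\hat\vp,\hat\eta,\hat\lambda,\hat\gamma)=R^{-3/2}\big(\vp,\ \eta,\ \ln(\lambda^2/\eps^2),\ \gamma-\gamma^0\big),\qquad\hat p=R^{-1/2}p .
$$
Put $\hat\beta=\tau\ell_RR^{-1/2}(\beta-\beta^0)$ in Case II, and $\hat\beta=R^{-1/2}(\beta-\beta^0)$ in Case III. By Lemma \ref{incr}, $\hat\lambda,\hat\gamma,\hat\beta$ converge locally uniformly on $(-\infty,0]$. Their limits, denoted by the same letters, vanish at $s=0$ and satisfy
\begin{equation}\label{growth}
|\hat\lambda|+|\hat\gamma|\lesssim(1+|s|)^{3/4},\qquad|\hat\beta|\lesssim(1+|s|)^{1/4}.
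\end{equation}
Also $\hat p\to0$ in Case II, and $\hat p$ converges weakly-$*$ in $L^\infty$ in Case III. Consider
\begin{align*}
\vp^\sharp&=R^{-3/2}\big(u/U^0-1-\beta^0\cdot K^0\big)=(U/U^0)\hat\vp+\Pi_1,\\
\eta^\sharp&=R^{-3/2}\big(v-V^0-\gamma^0-\beta^0\cdot(K^0+x)\big)=\hat\eta+\Pi_2 .
\end{align*}
We work on compact sets, which in Case II must avoid $y=0$. On them, Lemma \ref{lemK} shows that $U/U^0\to1$ in $C^2_y$, and that $(\Pi_1,\Pi_2)$ converges in $C^2_y$ to
\begin{align*}
&\big(\hat\lambda+\hat\beta\cdot y,\ \ \hat\gamma+\hat\beta\cdot y\big)&&\text{in Case II},\\
&\big(\hat\lambda(1-2W)+\hat\beta\cdot K,\ \ \hat\gamma-2\hat\lambda W+\hat\beta\cdot(K+y)\big)&&\text{in Case III}.
\end{align*}
In the limit in Case III, the functions $U,V,W,K$ are taken with $\lambda=1$.

By \eqref{E2}, $\tau\eta^\sharp_s-\Delta\eta^\sharp$ is locally bounded. By \eqref{E1}, $\vp^\sharp$ solves an equation of the form $U^0\vp^\sharp_s=\nabla\cdot(U^0(\nabla\vp^\sharp+O(1)))+o(1)U^0$. Interior estimates show that $\hat\vp$, $\hat\eta$ and $\nabla\hat\eta$ converge locally uniformly, up to $s=0$. The terms $G,g_1,g_2$ disappear in the limit. By \eqref{bad}, the limit $(\hat\vp,\hat\eta)$ is not zero. We now show that it must be zero.

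\medskip
\textbf{Case II.} Here $|\hat\vp|+|\hat\eta|\le C|y|^{3/2}$. The function $\hat\eta+\hat\gamma+\hat\beta\cdot y$ is locally bounded, and solves $\tau\partial_s g=\Delta g$ for $y\ne0$. In two dimensions the line $y=0$ is removable. By \eqref{growth} the growth is subquadratic in the parabolic sense, so this function is affine in $y$ and independent of $s$. Since $\hat\eta=O(|y|^{3/2})$, we conclude that $\hat\eta$, $\hat\gamma$ and $\hat\beta$ vanish.

Next we apply Lemma \ref{virial} with a fixed multiple of $R$ as radius. Since $m\asymp\eps^2L$ and $L\lesssim\ell_R+|\ln R|$, on time intervals of length $O(R^2)$ it gives
$$
|[\ln\lambda^2]-\tau[\gamma]|\lesssim R^2(1+|\ln R|)+R^{3/2}/\ell_R=o(R^{3/2}).
$$
Thus $\hat\lambda=\tau\hat\gamma=0$, and the limit of \eqref{E1} is $\hat\vp_s=\Delta\hat\vp-4|y|^{-2}y\cdot\nabla\hat\vp$. We compare $\pm\hat\vp$ with the supersolution $Cn^{-1/2}(|y|^2-s)$ on $\{0<|y|<n,\ -n^2<s\le0\}$. Letting $n\to\infty$ gives $\hat\vp=0$, a contradiction.

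\medskip
\textbf{Case III.} Here $|\hat\vp|+|\hat\eta|\lesssim(1+|y|)^{3/2}$, the conditions \eqref{orth} hold, and
\begin{equation}\label{core}
U\vp^\sharp_s=\nabla\cdot\big(U[\nabla(\hat\vp-\hat\eta)+\hat p]\big),\qquad\tau\eta^\sharp_s=\Delta\hat\eta+U\hat\vp+\tau\hat p\cdot\nabla V .
\end{equation}
Let $\hat a(s)=\int_0^s(\hat p+\hat\beta)$. By Lemma \ref{lemK} and \eqref{ident}, the pair
$$
(\phi^*,h^*)=(\vp^\sharp-\hat a\cdot\nabla V,\ \eta^\sharp-\hat a\cdot\nabla V)
$$
solves \eqref{lin}. It has polynomial growth, so it is a polynomial in $s$ by Lemma \ref{liouville}(i).

By \eqref{orth}, $\int ZU\phi^*$ and $\int ZU\phi^*y$ are nonzero multiples of $\hat\lambda$ and $\hat a$. Also $\int Z\nabla(h^*-\phi^*)=\hat\beta$ and $\int Zh^*=\hat\gamma-2\hat\lambda\int ZW$. Hence all these parameters are polynomials in $s$, and so are $\hat p$, $\hat\vp$ and $\hat\eta$. By \eqref{growth}, $\hat\lambda$, $\hat\gamma$ and $\hat\beta$ vanish. The quantities $\hat p,\hat\vp,\hat\eta$ are bounded in $s$, so they do not depend on $s$.

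By \eqref{core}, $g=\hat\vp-\hat\eta+\hat p\cdot y$ now solves $\nabla\cdot(U\nabla g)=0$. Testing with $g\psi_n^2$ gives
$$
\int U|\nabla g|^2\psi_n^2\le4\int Ug^2|\nabla\psi_n|^2\lesssim1/n,
$$
so $g$ is constant. The last condition in \eqref{orth} yields $\hat p=0$. Then $\Delta\hat\vp+U\hat\vp=0$. Lemma \ref{liouville}(ii) and \eqref{orth} give $\hat\vp=0$ and then $\hat\eta=0$, a contradiction.
\end{proof}

\subsection{From trapping to blow-up: the proof of Theorem \ref{main}}

Fix $A$ according to Lemmas \ref{barrier} and \ref{inner}, and so large that the data satisfy (B1) and (B4) strictly. Then fix $B$ according to Lemma \ref{mass}, and take $d_0$ small. For $\varsigma\in[\frac34,\frac32]$ let $T(\varsigma)>0$ be the supremum of those $t<T_m$ for which the solution is trapped on $[0,t]$. By \eqref{speed}, $T(\varsigma)\lesssim d_0^2\Lambda(d_0)$. By Lemmas \ref{signal}--\ref{barrier}, \ref{laws} and \ref{inner}, the inequalities (B1)--(B5) are strict at all trapped times.

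It remains to control $X$. In the original variables, \eqref{ode} and Gronwall's lemma give
$$
X(t_2)-1=e^{\kappa(t_2-t_1)/d(t_1)^2}\big(X(t_1)-1\big)+o(1)\qquad\text{for }0\le t_2-t_1\le\tfrac12d(t_1)^2 .
$$
By iteration, if $\pm(X-1)>\frac14$ at some trapped time, then $\pm(X-1)>\frac18$ at all later trapped times. Hence the sets
$$
\mathcal S_\pm=\big\{\varsigma:\ \pm(X(t)-1)>\tfrac14\ \text{ for some }t\in[0,T(\varsigma))\big\}
$$
are disjoint. They are also relatively open. Indeed, the time $t$ in their definition can be chosen so that (B6) is strict on $[0,t]$, and then Lemma \ref{local} and the implicit function theorem apply. Since $X(0)=1/\varsigma+o(1)$, we have $\frac34\in\mathcal S_+$ and $\frac32\in\mathcal S_-$. By connectedness some $\varsigma$ lies in neither set. For this value, $|X-1|\le\frac14$ on $[0,T)$, where $T=T(\varsigma)<\infty$.

Suppose that $d(t)$ has a positive limit as $t\to T$. Then $u$, $v$ and $\nabla v$ are bounded, by \eqref{rough} and Lemma \ref{signal}, so $T<T_m$. The parameters have bounded derivatives, so the solution is trapped on $[0,T]$, with all inequalities strict. It is then trapped beyond $T$, which is impossible. Hence $d(t)\to0$.

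Now \eqref{speed}, (B3) and (B6) give
$$
T-t\asymp d^2L,\qquad L\asymp|\ln(T-t)|^{\frac1{2N+1}},\qquad\eps^2\asymp e^{-L}/L\to0 .
$$
By (B1) and \eqref{rough},
$$
\|u(\cdot,t)\|_{L^\infty}\asymp\lambda^{-2}\asymp\frac{L^2e^L}{T-t}.
$$
Thus $T=T_m$, and \eqref{rates} holds.

On compact subsets of $\bar\Omega\setminus\{0\}$ the functions $u,\nabla v,\nabla w$ remain bounded. By H\"older estimates $u$ converges there to a function $u_T$, while $U_j\to0$. By \eqref{rough} the family $u-\sum U_j$ is uniformly integrable, and \eqref{profile} follows. Finally, $\int_\Omega u_0=8\pi N+\varsigma e^{-L_0}\to8\pi N$ as $d_0\to0$. Undoing the normalization of $\chi$ completes the proof. \qed

\end{document}
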